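# Aging for a Brownian polymer in a continuous Gaussian environment: the autocorrelation exponent equals the dimension

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study a Brownian polymer in $\mathbb R^d$, in a Gaussian field that is white in time and has finite range in space. Its free energy $h(t,x)$ solves the KPZ equation with flat initial condition. In every dimension and throughout the strong disorder phase, we prove that the covariance of $h(s,0)$ and $h(t,0)$ in the aging regime is $\operatorname{Var}h(s,0)\,(\ell(s)/\ell(t))^d$, up to powers of $\log(t/s)$. Here $\ell$ is the root mean square displacement of the polymer. The autocorrelation exponent is therefore exactly $d$, as predicted by Krech and by Kallabis and Krug. No unproved scaling hypothesis is used.

## 1. Introduction

Let $d\ge1$. The free polymer is a Brownian motion $b$ in $\mathbb R^d$ started at $0$, with expectation $E_b$. The environment is built from a white noise $\eta$ on $\mathbb R_+\times\mathbb R^d$, with law $\mathbf P$, and a nonzero Lipschitz function $\varphi\ge0$ supported in the unit ball:
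$$W(t,x)=\int_0^t\!\!\int\varphi(x-y)\,\eta(ds,dy).$$
Its covariance is $(t\wedge s)Q(x-y)$, where $Q(x)=\int\varphi(y)\varphi(x+y)dy$.

For $\beta>0$, the polymer measure $G_t$ has density $Z_t^{-1}\exp(\beta\int_0^tW(ds,b_s))$ with respect to Wiener measure. We denote its expectation by $\langle\cdot\rangle_t$. The limit $p(\beta)=\lim t^{-1}\mathbf E\log Z_t$ exists [RT]. Our standing assumption is *strong disorder* in the sense of [BTV]:
$$p(\beta)<\beta^2Q(0)/2. \tag{1.1}$$
It holds for large $\beta$ in every dimension [CTV], and for all $\beta$ when $d=1$ [La]. The two basic scales of the model are
$$\sigma(t)=(\operatorname{Var}\log Z_t)^{1/2},\qquad \ell(t)=\big(\mathbf E\langle|b_t|^2\rangle_t\big)^{1/2}.$$

One expects $\sigma(t)\approx t^\chi$ and $\ell(t)\approx t^\alpha$. For $d=1$, Bezerra, Tindel and Viens [BTV] obtained the lower bound $3/5$ for the wandering exponent, following Petermann [Pe]. Lacoin [La] proved superdiffusivity in higher dimension when $Q$ decays slowly. For short-range noise and $d\ge2$, the values of $\chi$ and $\alpha$ come from simulations [Ol].

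One exponent does have a predicted exact value in all dimensions. Set
$$h(t,x)=\log E_b\exp\Big(\beta\int_0^tW(du,x+b_{t-u})\Big).$$
This field solves the KPZ equation with flat initial condition, and $h(t,0)$ has the law of $\log Z_t$. The *autocorrelation exponent* $\lambda$ is defined informally by
$$\operatorname{Cov}(h(s,0),h(t,0))\approx\sigma(s)^2\big(\ell(s)/\ell(t)\big)^{\lambda},\qquad 1\ll s\ll t.$$
Krech [Kr] and Kallabis and Krug [KK] predicted $\lambda=d$; see [OKG] for simulations with $d=2$. For $d=1$ this is also a conjecture of Ferrari and Spohn [FS]. Basu, Ganguly and Zhang [BGZ] proved it for exponential last passage percolation, using integrability. We are aware of no proof for a model with $d\ge2$ at strong disorder. Our main result is the following.

**Theorem 1.1.** *Let $d\ge1$ and assume (1.1). There are $c,C,s_0>0$ such that, for $s\ge s_0$, $2s\le t\le s^{\log s}$ and $|z|\le c\,\ell(t)$,*
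$$\Lambda^{-C}\sigma(s)^2\Big(\frac{\ell(s)}{\ell(t)}\Big)^d\le\operatorname{Cov}\big(h(s,z),h(t,0)\big)\le\Lambda^{C}\sigma(s)^2\Big(\frac{\ell(s)}{\ell(t)}\Big)^d,$$
*where $\Lambda=2+\log(t/s)$. The upper bound holds for all $t\ge2s$ and all $z$.*

The proof requires that fluctuations grow polynomially from one scale to the next. We know of no published result that provides this, so we include a full proof.

**Theorem 1.2.** *There is a universal constant $a>0$ such that, under (1.1), for $t\ge s\ge s_0$ and $w>0$,*
$$\frac{\sigma(t)}{\sigma(s)}\ge c\Big(\frac ts\Big)^{a/d},\qquad c\,t\sigma(t)\le\ell(t)^2\le C\,t\sigma(t),\qquad \mathbf E\,G_t(|b_t|\le w)\le C\Big(\frac w{\ell(t)}\Big)^d.$$

In particular, the polymer is superdiffusive, with exponent at least $\frac12+\frac a{2d}$. The two theorems identify $\lambda$ without assuming that $\chi$ or $\alpha$ exists.

**Corollary 1.3.** *Under (1.1),*
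$$\lim_{\rho\to\infty}\ \limsup_{s\to\infty}\left|\frac{\log\big[\operatorname{Cov}(h(s,0),h(\rho s,0))/\sigma(s)^2\big]}{\log[\ell(s)/\ell(\rho s)]}-d\right|=0.$$

Several of our tools come from elsewhere.

- Chen's Gaussian convexity theorem [Ch] has been applied to polymers by Liu and Xie [LX].
- Recentering the disorder at a Gibbs sample to obtain a log-concave law is used for spin glasses by Aronow and Lopatto [AL].
- Section 5 uses fractional moment coarse graining in the style of [CV], and Lemma 6.1 is in the spirit of Dekking and Host [DH].
- The comparison of shifted tubes goes back to [Pe, BTV]. A conditional form of $\chi=2\alpha-1$ is proved in [AD].
- Positive association also underlies the lower bound in [BGZ].

Section 2 fixes notation, and Section 3 explains the strategy and states the key proposition. Sections 4–6 prove that proposition. Section 7 proves Theorem 1.2, and Section 8 proves Theorem 1.1.

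## 2. Preliminaries; partition functions; strong disorder

Constants $c,C>0$ may change from line to line. They may depend on $d,\beta,\varphi$, unless they are called universal.

For a deterministic continuous path $\zeta$, the field $W(du,x+\zeta_u)$ has the law of $W$. We call this *shear invariance*. The law of $W$ is also invariant under $x\mapsto-x$ and under time reversal.

Let $\mathcal Z(s,x;t,y)$ be the average of $\exp(\beta\int_s^tW(du,\gamma_u))$ over a Brownian bridge $\gamma$ from $(s,x)$ to $(t,y)$. By shear invariance it is stationary in $(x,y)\in\mathbb R^{2d}$. Jensen's inequality shows that $\mathbf E\log\mathcal Z(0,0;t,0)$ is nonnegative, superadditive, and at most $\mathbf E\log Z_t$. Let $f\in[0,p(\beta)]$ be its growth rate. With $p_t$ the heat kernel, set
$$U(s,x;t,y)=\log\mathcal Z(s,x;t,y)-f(t-s),\qquad F(s,x;t,y)=U(s,x;t,y)+\log p_{t-s}(y-x).$$
The kernels $e^F$ satisfy the Chapman–Kolmogorov equation and are independent over disjoint time intervals.

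From now on we subtract $ft$ from $h$, so that $h(t,x)=\log\int e^{F(0,y;t,x)}dy$. For fixed $t$, write $H=h(t,0)$. Let $\Gamma$ be the corresponding Gibbs measure on paths $\gamma_u=b_{t-u}$, and let $\mathbb P$ be the joint law of the noise and $\gamma$. Under $\mathbb P$, the point $\gamma_0$ has the law of $b_t$ under $\mathbf E G_t$.

If $X$ is a stationary field and $\pi$ is an independent random probability measure, Jensen's inequality gives, for $\theta\in\mathbb R$ and $0\le q\le1$,
$$\log\!\int\! e^Xd\pi\ge\int\! Xd\pi,\qquad \mathbf Ee^{\theta\int Xd\pi}\le\mathbf Ee^{\theta X(0)},\qquad \mathbf E\Big(\int\! e^Xd\pi\Big)^q\ge\mathbf Ee^{qX(0)}. \tag{2.1}$$

Put
$$U_t=U(0,0;t,0),\qquad D(t)=-\mathbf EU_t,\qquad \psi_t(q)=\log\mathbf Ee^{qU_t}.$$
The function $D$ is subadditive, $0\le D(t)\le ft$, and $D(t)=o(t)$. Jensen's inequality and Gaussian concentration give $-qD(t)\le\psi_t(q)\le Cq^2t$ for $q\ge0$. For $q\in[0,1]$, concavity of $x^q$ shows that $\psi_t(q)$ is superadditive in $t$. Hence $\psi_t(q)/t$ converges to its supremum, which is nonnegative. We use (1.1) only through its consequence $\psi_t(1)>0$.

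Define
$$\tau(q)=\inf\{t:\psi_t(q)>1\}\ge cq^{-2}.$$
Since $\psi_t(q)/q$ is nondecreasing in $q$, the function $\tau$ is nonincreasing.

**Finite approximations.** Take a partition of the time axis that contains the finitely many times under consideration, and freeze the path on each of its intervals. In the Fourier representation of $W$ [BTV, Section 2], round the frequencies to a finite set. The energy of a path becomes a finite sum
$$\mathcal X(\gamma,g)=\sum_{m,n}c_{mn}\big(g_{mn}\cos(\omega_n\cdot\gamma_m)+g'_{mn}\sin(\omega_n\cdot\gamma_m)\big),$$
where $g=(g_{mn},g'_{mn})$ is a standard Gaussian vector. As the approximation is refined, the energy of each continuous path converges in $L^2$ and keeps the same variance. Thus the partition functions converge in $L^2$, and their moments of all real orders converge.

Chen [Ch, Theorem 1] proved that if $\Psi$ is convex and $\mathbf Ee^{q\Psi(g)}<\infty$ for all $q>0$, then $q^{-1}\log\mathbf Ee^{q\Psi(g)}$ is convex on $\mathbb R$. Passing to the limit, we get that
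$$q\mapsto\psi_t(q)/q\ \text{ is convex on }\mathbb R,\text{ with value }-D(t)\text{ at }0. \tag{2.2}$$

We also need a crude regularity estimate. We always use continuous versions of the fields.

**Lemma 2.1.** *Let $R$ be large and $t\le R$. Let $\omega$ be the largest increment of $U(0,\cdot\,;t,\cdot)$ between points of $[-R^3,R^3]^{2d}$ at sup-distance at most $R^{-7}$. Then $\mathbf P(\omega>v)\le e^{-vR^2}$ for $v\ge1$. The same holds for $h(t,\cdot)$.*

*Proof.* Take two pairs of endpoints at distance $\varepsilon\le1$, and let $X,X'$ be the energies of the two affine shifts of one bridge. Write $X=(1-\varepsilon)X'+\varepsilon X''$. Since $Q(0)-Q(x)\le C|x|^2$, the centered Gaussian field $X''$ has variance at most $CR$.

By convexity, the corresponding log partition functions satisfy $U-U'\le\varepsilon(U''-U')$. For $p\ge R$, Gaussian concentration bounds the $L^p$ norms of $U'$ and $U''$ by $Cp$. By symmetry, $\|U-U'\|_p\le Cp\varepsilon$. Dyadic chaining gives
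$$\|\omega\|_p\le Cp\sum_{2^{-m}\le 2R^{-7}}2^{-m}(R^32^m)^{2d/p}\le pR^{-3}.$$
Apply Markov's inequality with $p=vR^2$. The proof for $h$ is the same. ∎

## 3. Discussion of the results; strategy of proof

If $\sigma(t)$ is of order $t^\chi$, our theorems give $\alpha=(1+\chi)/2$ and
$$\operatorname{Corr}(h(s,0),h(t,0))=(s/t)^{\chi+d\alpha+o(1)}.$$
This is the form of the prediction in [KK]. We do not prove that $\chi$ exists. We also do not remove the factors $\Lambda^{\pm C}$, which are probably unnecessary.

The mechanism is as follows. The variable $h(s,z)$ depends essentially on a box of height $s$ and width $\ell(s)$. The polymer of length $t$ visits that box with probability about $(\ell(s)/\ell(t))^d$. When it does, the box moves both free energies by about $\sigma(s)$.

The lower bound is the delicate part, because it concerns the size of a fluctuation given a rare event. We treat it with a joint log-concavity property of energies and positions, and with an inequality for associated variables. This avoids having to show that the two polymers coalesce.

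All errors are controlled by the next statement.

**Proposition 3.1.** *There are a universal $a>0$ and a nondecreasing function $T$, with $T(t)\le C\sqrt t$, such that the following hold for large $s\le t$. Put $L(t)=\sqrt{tT(t)}$.*

*(a) $c(t/s)^{a/d}\le T(t)/T(s)\le C(t/s)^C$.*

*(b) $\mathbf Ee^{c|U_t|/T(t)}\le C$ and $\mathbf Ee^{c|H|/T(t)}\le C$. If $M\ge1$ and $X$ is the supremum of $U(0,x;t,y)$ or of $h(t,x)$ over $|x|,|y|\le ML(t)$, then $\mathbf Ee^{cX/T(t)}\le CM^{2d}$.*

*(c) $\psi_t(q)\ge c\,(qT(t))^2$ for $q\ge C/T(t)$.*

The scale $T$ is roughly defined by $\tau(1/T(t))=t$. Suppose it stays nearly constant over $k$ consecutive triadic scales. Section 5 then shows that the energy accumulated along the polymer oscillates by about $dkT$ at most. On the other hand, log-concavity allows us to insert a jump of size $ckT$ at a prescribed time, with probability $e^{-c'k}$. Section 6 shows that such cheap jumps force an oscillation of order $k^2T$. Hence $k$ is at most of order $d$.

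## 4. The environment seen from the path

Call a random vector $Y$ *upper log-concave* if
$$P(Y\in\mathcal C)\ge P(Y\in\mathcal A)^{1-\lambda}P(Y\in\mathcal B)^\lambda \tag{4.1}$$
for all $\lambda\in(0,1)$ and all closed increasing sets with $(1-\lambda)\mathcal A+\lambda\mathcal B\subset\mathcal C$. By the Prékopa–Leindler inequality, this holds when the coordinates of $Y$ are concave functions of a vector with a log-concave density.

The property passes to weak limits. Indeed, translate the three sets by $-\varepsilon(1,\dots,1)$, apply the portmanteau theorem, and let $\varepsilon\downarrow0$.

For a real upper log-concave $X$, the function $x\mapsto P(X\ge x)$ is log-concave. Thus
$$P(X\ge m)\ge\tfrac12\ \text{ and }\ P(X\ge m+v)\le\tfrac14\quad\Longrightarrow\quad Ee^{(X-m)/(2v)}\le10, \tag{4.2}$$
because the hypotheses imply $P(X\ge m+jv)\le2^{-j}$ for all integers $j\ge0$.

For $\kappa\in[0,1)$ and $R>0$, define a law $\mathbb P_\kappa$ as follows. Bias the environment by $e^{\kappa U_R}$. Sample $\gamma$ from the polymer measure from $(0,0)$ to $(R,0)$. Finally, add an independent exponential variable $S$ of rate $1-\kappa$.

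**Lemma 4.1.** *(i) Let $0=t_0<\dots<t_N=R$. Under $\mathbb P_\kappa$, the vector*
$$Y_{ij}=F(0,0;R,0)+S-F(0,0;t_i,\gamma_{t_i})-F(t_j,\gamma_{t_j};R,0),\qquad0\le i<j<N,$$
*is upper log-concave. The term with $t_0=0$ is read as $0$.*

*(ii) Let $s,u\le t$. Let $H'$ be obtained from $H$ by resampling the noise on $[0,s]$, and let $S$ be an independent exponential variable of rate $1$. Under $\mathbb P$, the vector $(\gamma_u,-\gamma_u,H+S,H+S-H')$ is upper log-concave. In particular, $\gamma_u$ has a log-concave law.*

*Proof.* *Step 1: the finite model.* Let $K(\gamma)$ be the quadratic action of the discretized path. There is an orthogonal matrix $O_\gamma$ such that $\mathcal X(\gamma+\zeta,g)=\mathcal X(\zeta,O_\gamma g)$ for all $\zeta$. Put $\tilde g=O_\gamma g$.

Consider the log partition function of a time interval $I$ whose endpoints lie on $\gamma$. Writing its paths as $\gamma+\zeta$, we see that it equals $A_I(\gamma,\tilde g)-K_I(\gamma)$, where
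$$A_I=\text{const}+\log\int\exp\big(-\nabla K_I(\gamma)\cdot\zeta-K_I(\zeta)+\mathcal X_I(\zeta,\tilde g)\big)d\zeta.$$
The exponent is affine in $(\gamma,\tilde g)$, so $A_I$ is convex.

Set $w=A_{[0,R]}+S$. The density of $(\gamma,\tilde g,w)$ is proportional to
$$\exp\big(-\tfrac12|\tilde g|^2+\mathcal X(0,\tilde g)-\kappa K(\gamma)-(1-\kappa)w\big)\,\mathbf 1\{w\ge A_{[0,R]}(\gamma,\tilde g)\},$$
which is log-concave. Moreover,
$$Y_{ij}=w-A_{[0,t_i]}-A_{[t_j,R]}-K_{[t_i,t_j]}(\gamma)$$
is concave. This proves (i) for the finite model.

For (ii), take $\kappa=0$ and leave the initial point free. Rotate the resampled Gaussian coordinates by $O_\gamma$ as well. They remain standard and independent of the other variables. Then $H'=A'-K$ with $A'$ convex, so $H+S=w-K$ and $H+S-H'=w-A'$ are concave.

*Step 2: the limit.* Write the expectation of a bounded, continuous, nonnegative test function as an integral over the finitely many positions involved. For fixed positions, all partition functions converge in probability. The normalizing constants also converge. Fatou's lemma therefore gives weak convergence, and (4.1) follows.

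For the last assertion, apply (4.1) to the sets $\{(x,-x):x\in A\}+\mathbb R_+^{2d}$ with $A$ compact. ∎

## 5. Initial moment computations

**Proposition 5.1.** *Let $r$ be large, $1/r\le q\le1/2$, and $3r\le R<\tau(2q)/2$. Let $\Delta$ be the centered cube of side $\sqrt{r/q}$, and set*
$$\Theta=2qD(r)+d\log(R/r)+6d+Cq\log R.$$

*(i) For $r\le t\le R$, we have $\log\mathbf Ee^{qX}\le\Theta$ when $X$ is any of*
$$U_t^*=\sup_{\Delta\times\Delta}U(0,\cdot\,;t,\cdot),\qquad\sup_{y\in\mathbb R^d}F(0,0;t,y),\qquad\sup_\Delta h(t,\cdot).$$

*(ii) For all $u>0$, $\psi_u(q)\le\Theta u/R$.*

*(iii) For $3r\le t\le R$, $qD(t)\le\psi_t(-q)\le4\Theta$.*

*Proof.* *Step 1: from boxes to points.* Let $I=\iint_{\Delta\times\Delta}e^{U(r,x;r+t,y)}dx\,dy$. For $x,y\in\Delta$,
$$p_r(x)p_t(y-x)p_r(y)\ge t^{-C}e^{-d/q}.$$
In $e^{F(0,0;t+2r,0)}$, restrict the positions at times $r$ and $r+t$ to $\Delta$. Condition on the middle interval and apply Jensen's inequality to the two outer ones. This gives
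$$\mathbf Ee^{qU_{t+2r}}\ge t^{-Cq}e^{-d-2qD(r)}\,\mathbf EI^q.$$

Take $\omega$ from Lemma 2.1, with $t$ in place of $R$. After a time shift, $e^{U_t^*}\le t^{14d}e^\omega I$. We have $\|I^q\|_2\le e^{Ct}$, $\mathbf EI^q\ge e^{-Ct}$, and $\|e^\omega\mathbf 1_{\omega>1}\|_2\le Ce^{-t^2/2}$. Hence $\mathbf E[e^{q\omega}I^q]\le2\mathbf EI^q$. Setting
$$m_t=(6\sqrt{t/r})^d\,|\Delta|^q\,\mathbf Ee^{qU_t^*},$$
we obtain
$$\log m_t\le\psi_{t+2r}(q)+\Theta-1\le\Theta. \tag{5.1}$$
The last inequality uses $t+2r<\tau(q)$.

*Step 2: summing over boxes.* Tile $\mathbb R^d$ by translates $\Delta_n$ of $\Delta$. Let $M_n$ be the supremum of $e^{F(0,\cdot;t,\cdot)}$ over $\Delta\times\Delta_n$. We have
$$\sum_{j\in\mathbb Z}e^{-r(|j|-1)_+^2/(2t)}\le3+\sqrt{2\pi t/r}\le6\sqrt{t/r}.$$
By stationarity of $U$, it follows that $|\Delta|^q\sum_n\mathbf EM_n^q\le m_t$. Subadditivity of $x^q$, time reversal and (5.1) give (i).

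Decomposing a path according to the boxes visited at times $t,2t,\dots$ gives, in the same way, $\mathbf Ee^{qF(0,0;nt,0)}\le m_t^n$. Letting $n\to\infty$,
$$0\le\sup_u\psi_u(q)/u\le t^{-1}\log m_t.$$
Taking $t=R$ proves (ii). Together with (5.1), the bound $\log m_t\ge0$ shows that $\psi_t(q)\ge-\Theta$ for $3r\le t\le R$.

Finally, (2.2) at the points $-q,q,2q$ gives
$$\psi_t(-q)\le\psi_t(2q)-3\psi_t(q)\le1+3\Theta.$$
The first inequality in (iii) is Jensen's inequality. ∎

## 6. Proof of Proposition 3.1

### 6.1 The cost of a jump in the energy

Let $N=3^k$, let $\mathsf e:\{0,\dots,N-1\}\to\mathbb R$, and let $v>0$. Write $M(J)=\max_J\mathsf e$. A triadic interval $J$ with at least three points is *uneven* if one of its thirds $I$ satisfies $M(I)<M(J)-v$. A point is *bad* if it belongs to at least $k/10$ uneven intervals.

**Lemma 6.1.** *If $\max\mathsf e-\min\mathsf e\le kv/100$, there are at most $Ne^{-k/100}$ bad points.*

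*Proof.* Descend the triadic tree, choosing a third uniformly at each step. Let $n$ be the number of uneven intervals met. Let $m$ be the number of steps at which $M$ drops by more than $v$, so that $m\le k/100$.

At an uneven interval, such a drop has probability at least $1/3$. Hence $E[(6/5)^n2^{-m}]\le1$, and
$$P(n\ge k/10)\le2^{k/100}(5/6)^{k/10}\le e^{-k/100}.\qquad∎$$

Now let $s$ be large and let $k\ge k_0$, where $k_0\ge1200$ is universal. Put
$$R=3^ks,\qquad t_i=is,\qquad B=\frac{kv}{600},\qquad\theta=\frac k{4000v}.$$
Let $\mathcal E$ be the event that, for every $1\le i\le N$, both $F(0,0;t_i,\cdot)$ and $F(R-t_i,\cdot\,;R,0)$ are at most $B$ everywhere and at least $-B$ at the origin.

**Proposition 6.2.** *There is $C_0\ge2$ with the following property. Suppose that $\kappa\in[0,1)$, $\psi_R(\kappa)\le0$, and $v\ge C_0(\log R)/(1-\kappa)$. Suppose also that $\mathcal E^c$ has probability at most $e^{-k}$ under both $\mathbf P$ and $\mathbb P_\kappa$. Then*
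$$\psi_s(\kappa+\theta)\le(\kappa+\theta)kv+\log(5+4\kappa/\theta).$$
*In particular, $\psi_s(\theta)<k^2$ when $\kappa=0$.*

*Proof.* Write $F=F(0,0;R,0)$ and $\mathsf e(i)=F(0,0;t_i,\gamma_{t_i})$, with $\mathsf e(0)=0$.

*Step 1: the energy profile.* Let $\mu_j$ be the Gibbs density of $\gamma_{t_j}$. Then
$$Y_{ij}=\mathsf e(j)-\mathsf e(i)+\delta_j,\qquad\delta_j=S-\log\mu_j(\gamma_{t_j}).$$
The law of $(W,\gamma)$ under $\mathbb P_\kappa$ has a density of $L^2$ norm at most $e^{CR}$ with respect to the product of $\mathbf P$ and the free bridge. Thus, outside $\mathbb P_\kappa$-probability $e^{-R^2/3}$, we have $\gamma_{t_j}\in[-R^2,R^2]^d$, and the two fields defining $\mu_j$ have $\omega\le1$.

In that case $\log\mu_j$ varies by at most $3$ on a cube of side $R^{-7}$ containing $\gamma_{t_j}$. Hence $\mu_j(\gamma_{t_j})\le e^3R^{7d}$. Also, the part of $[-R^2,R^2]^d$ where $\mu_j<R^{-2d-3}$ has Gibbs mass at most $2^dR^{-3}$.

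Note that $R\ge N\ge e^k$. For $C_0$ large, the event $\mathcal G=\mathcal E\cap\{\max_j|\delta_j|\le v\}$ therefore has $\mathbb P_\kappa$-probability at least $1-3e^{-k}$. On $\mathcal G$,
$$-2B-v\le F+S-\delta_j-F(t_j,\gamma_{t_j};R,0)=\mathsf e(j)\le B.$$
Since $3B+v\le kv/100$, Lemma 6.1 applies on $\mathcal G$.

*Step 2: a large jump is unlikely.* At least half of the points have $k/5$ or more ternary digits equal to $1$. Among these, choose $u$ with
$$\mathbb P_\kappa(\mathcal G,\ u\text{ is bad})\le2e^{-k/100}.$$
Consider the triadic intervals $J$ whose middle third contains $u$. For such a $J$, with left and right thirds $J^-$ and $J^+$, set
$$m_J(y)=\max_{j\in J^+}\min_{i\in J^-}y_{ij}.$$
Let $\mathcal A_x$ be the set of $y$ such that $m_J(y)\ge x$ for at least $k/10$ of these intervals. It is closed and increasing.

On $\mathcal G$, the number $m_J(Y)$ is within $v$ of $M(J^+)-M(J^-)$. So if $u$ is not bad, then $Y\in\mathcal A_{-2v}$. If $Y\in\mathcal A_{3v}$, then $u$ is bad. Consequently,
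$$\mathbb P_\kappa(Y\in\mathcal A_{-2v})\ge\tfrac12,\qquad\mathbb P_\kappa(Y\in\mathcal A_{3v})\le5e^{-k/100}.$$

For $X\ge kv$, let $\mathcal B=\{y:y_{ij}\ge X/2\text{ for all }i\le u<j\}$ and $\lambda=10v/X$. Then $(1-\lambda)\mathcal A_{-2v}+\lambda\mathcal B\subset\mathcal A_{3v}$. Lemma 4.1 gives $\mathbb P_\kappa(Y\in\mathcal B)^\lambda\le10e^{-k/100}\le e^{-k/200}$, that is,
$$\mathbb P_\kappa(Y\in\mathcal B)\le e^{-2\theta X}. \tag{6.1}$$

*Step 3: producing a jump.* Keep those conditions in $\mathcal E$ that concern intervals inside $[0,t_u]$ or $[t_{u+1},R]$. They hold with $\mathbf P$-probability at least $1/2$, independently of the event $U(t_u,0;t_{u+1},0)\ge X$.

Suppose that both events occur, and that $\omega\le1$ on each of the three intervals. Integrating over cubes of side $R^{-7}$ at times $t_u$ and $t_{u+1}$ gives
$$F\ge X-2B-v\ge X-kv.$$
It also gives $Y_{ij}\ge F-2B\ge X/2$ for $i\le u<j$, whatever $\gamma$ and $S$ are.

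Since $\psi_R(\kappa)\le0$, the environment has density at least $e^{\kappa F}$ under $\mathbb P_\kappa$. By (6.1),
$$\tfrac12\mathbf P(U_s\ge X)-3e^{-R^2}\le e^{\kappa kv-(\kappa+2\theta)X}.$$
It follows that
$$\mathbf P(U_s\ge X)\le4e^{\kappa kv-(\kappa+2\theta)X},\qquad X\ge kv.$$
Indeed, this is trivial if the left side is below $e^{-2X}$, since $\kappa+2\theta\le2$. Otherwise Gaussian concentration forces $X\le Cs$, and the left side exceeds $12e^{-R^2}$. Integrating this tail bound proves the proposition. ∎

To check the hypothesis on $\mathcal E$, suppose that Proposition 5.1 applies with $3r\le s$, and that $v\ge C_0\log R$. Parts (i) and (iii), with time reversal, give
$$\mathbf P(\mathcal E^c)\le4\cdot3^ke^{4\Theta-qB/2}. \tag{6.2}$$
This is at most $e^{-k}$ when $qB\ge8\Theta+6k$.

### 6.2 Iteration over scales

*Step 1: $\lim_t\psi_t(q)/t>0$ for every $q\in(0,1]$.* Let
$$q_c=\sup\{q\in[0,1]:\psi_t(q)\le0\text{ for all }t\}.$$
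Since $\psi_1(1)>0$, we have $q_c<1$. Suppose $q_c>0$. Then $\tau(q_c)=\infty$.

Take $s=3^k$ and $R=9^k$, with $k\to\infty$. Proposition 5.1, with $q=q_c/2$ and a fixed $r$, gives $\Theta\le Ck$ and $D(R)\le Ck$. Choose $v=C_1k$, with $C_1$ so large that $v\ge C_0(\log R)/(1-q_c)$ and $\theta<\min(q_c,1-q_c)$. Here $\theta$ does not depend on $k$. Put $\kappa=q_c-\theta/2$.

By (6.2), $\mathbf P(\mathcal E^c)\le e^{-ck^2}$. Since $\psi_R(q_c)\le0$, Hölder's inequality gives
$$\mathbb P_\kappa(\mathcal E^c)\le e^{\kappa D(R)}\mathbf P(\mathcal E^c)^{1-\kappa/q_c}\le e^{-k}.$$
Proposition 6.2 now gives $\psi_s(q_c+\theta/2)\le Ck^2$. By the definition of $q_c$, the left side grows linearly in $s=3^k$. This is a contradiction, so $q_c=0$.

*Step 2: $q\log\tau(q)\to0$ as $q\to0$.* Suppose that $q\log\tau(2q)\ge\delta>0$ along a sequence $q\to0$. Take
$$k=\lfloor\delta/(3q)\rfloor,\qquad s=3^k,\qquad R=9^k,\qquad r=1/q.$$
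Proposition 5.1 applies, with $\Theta\le Ck$. If $v=C_1k$ with $C_1$ large, then $qB\ge8\Theta+6k$. Proposition 6.2 with $\kappa=0$ gives $\psi_s(\theta)<k^2$ for a fixed $\theta>0$. This contradicts Step 1.

*Step 3: a recursion.* Put $q_j=100^{-j}$, $\tau_j=\tau(q_j)$, and $\bar D(t)=\sup_{u\le t}D(u)$. Define
$$k_j=\log(\tau_{j+1}/\tau_j),\qquad\Theta_j=q_{j+1}\bar D(\tau_j)+dk_j+7d.$$
Let $j$ be large. Proposition 5.1 applies with $q=q_{j+1}/2$, $r=\tau_j$, and any $R\in[3\tau_j,\tau_{j+1}/2)$. By Step 2, $\Theta\le\Theta_j$.

Thus $q_{j+1}D(t)\le8\Theta_j$ for $3\tau_j\le t\le\tau_{j+1}/3$. Subadditivity gives the same bound for $t\le3\tau_j$. Using subadditivity once more,
$$q_{j+1}\bar D(\tau_{j+1})\le24\Theta_j,\qquad\text{so}\qquad\Theta_{j+1}\le\tfrac14\Theta_j+dk_{j+1}+7d. \tag{6.3}$$

Next let $k=\lceil K_0\sqrt{\Theta_j}\rceil$, where $K_0$ is a large universal constant. Choose $s_j\in[\tau_j,2\tau_j]$ with $\psi_{s_j}(q_j)>1$. Set $s=k^2s_j$ and $R=3^ks$. By superadditivity, $\psi_s(q_j)>k^2$.

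Suppose that $2R<\tau_{j+1}$. Take $v=k/(4000q_j)$, so that $\theta=q_j$. Step 2 gives $v\ge C_0\log R$. Moreover, by the choice of $K_0$,
$$qB=\frac{k^2}{4.8\cdot10^8}\ge8\Theta_j+6k.$$
Proposition 6.2 then gives $\psi_s(q_j)<k^2$, a contradiction. Hence $\tau_{j+1}\le4k^23^k\tau_j$, and so
$$k_j\le4K_0\sqrt{\Theta_j}.$$

Use this bound at index $j+1$ in (6.3), together with $4K_0d\sqrt x\le x/2+8K_0^2d^2$. We get $\Theta_{j+1}\le\frac12\Theta_j+30K_0^2d^2$. Therefore, for all large $j$,
$$k_j\le32K_0d,\qquad q_j\bar D(\tau_j)\le C. \tag{6.4}$$

*Step 4: conclusion.* Define $T(t)=1/q_{j+1}$ for $\tau_j\le t<\tau_{j+1}$. Since $\tau_j\ge cq_j^{-2}$, we have $T(t)\le C\sqrt t$. The lower bound in (a) follows from (6.4), with $a=(\log100)/(32K_0)$.

Apply Proposition 5.1(ii) with $q=q_j/2$, $r=\tau_j/9$ and $R=3r$. By (6.4), $\psi_u(q_j/2)\le Cu/\tau_j$. Since $\psi_u(q)/q$ is nondecreasing, there is a fixed $m$ such that
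$$\tau_{j+m}\ge3\tau_j\quad\text{for all large }j. \tag{6.5}$$
This proves the upper bound in (a).

Let $\tau_j\le t<\tau_{j+1}$. By (6.5), Proposition 5.1 applies with $q=q_{j+1+m}/2$, $R=t$ and $r=t/3$, and it has $\Theta\le C$. The side of $\Delta$ is at least $cL(t)$. Parts (i) and (iii), a covering by translates of $\Delta$, and (2.1) for the lower tail of $H$ give (b).

Finally, let $i=j-n$, where $n$ is a large fixed integer. By superadditivity, (6.4) and (6.5),
$$\psi_t(q_i)\ge\lfloor t/s_i\rfloor-q_i\bar D(2\tau_i)\ge1.$$
Since $D(t)\ge0$, (2.2) gives $\psi_t(q)\ge(q/q_i)^2$ for $q\ge q_i$. This is (c). ∎

## 7. Application of Girsanov's theorem

We first identify $T$:
$$cT(t)\le\sigma(t)\le CT(t). \tag{7.1}$$
The upper bound follows from Proposition 3.1(b). For the lower bound, apply (4.2) to $H+S$. Its median is at most $CT(t)$, and Chebyshev's inequality allows $v=C(\sigma(t)+1)$. With $q=1/(2v)$, (2.1) gives
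$$\psi_t(q)\le\log\mathbf Ee^{qH}\le CqT(t)+\log10.$$
Proposition 3.1(c) forces $qT(t)\le C$, which proves (7.1).

For $s<t$, let $H^s=\log\int e^{F(s,y;t,0)}dy$, and put $H^t=0$. This is the free energy with the noise on $[0,s]$ switched off.

**Lemma 7.1.** *For large $s\le t$, with $\rho=t/s$ and $M\ge1$,*
$$\mathbf Ee^{c|H-H^s|/T(s)}\le C\rho^C, \tag{7.2}$$
$$\mathbb P\Big(\max_{u\le s}|\gamma_u-\gamma_s|>ML(s)\Big)\le C\rho^Ce^{-cM^2}. \tag{7.3}$$

*Proof.* *Step 1: (7.2) implies (7.3).* Let $u<u'\le s$, let $\nu$ be a unit vector, and let $w>0$. Exponential tilting and Girsanov's theorem give
$$\Gamma\big(\nu\cdot(\gamma_u-\gamma_{u'})>w\big)\le\exp\Big(-\frac{w^2}{2(u'-u)}+\tilde H-H\Big).$$
Here $\tilde H$ is the free energy in an environment sheared only during $[0,u']$. In particular, $(\tilde H,H^s)$ has the law of $(H,H^s)$.

The left side is at most $1$, so we may raise the right side to the power $c/T(s)$. By (7.2) and Cauchy–Schwarz,
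$$\mathbb P\big(\nu\cdot(\gamma_u-\gamma_{u'})>w\big)\le C\rho^C\exp\Big(-\frac{cw^2}{(u'-u)T(s)}\Big).$$
Sum over the dyadic subintervals of $[0,s]$, with $w=cML(s)2^{-n/4}$ at level $n$. This proves (7.3).

*Step 2: proof of (7.2).* For $s=t$, this is Proposition 3.1(b). So (7.3) holds for $s=t$.

In general, $H-H^s=\log\int e^{h(s,y)}\pi(dy)$, where $\pi$ is independent of $h(s,\cdot)$. The lower tail follows from (2.1) and Proposition 3.1(b). If $\Gamma(|\gamma_s|\le ML(t))\ge1/2$, then
$$H-H^s\le\log2+\sup_{|y|\le ML(t)}h(s,y).$$
Hence $\mathbf P(H-H^s>MT(s)+1)\le Ce^{-cM^2}+C(M\rho)^Ce^{-cM}$. Integrating in $M$ gives (7.2). ∎

**Lemma 7.2.** *For $M\ge1$ there is a function $\hat H$ of the noise $\eta$ on $[0,t]\times\{|y|\le2ML(t)\}$ such that*
$$|\hat H|\le MT(t),\qquad\|H-\hat H\|_2\le CT(t)e^{-cM}.$$

*Proof.* Let $\varepsilon=\Gamma(\max_u|\gamma_u|>ML(t))$. The variable $H+\log(1-\varepsilon)$ depends only on the stated noise. Let $\hat H$ be its truncation to $[-MT(t),MT(t)]$. Then
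$$|H-\hat H|\le(|H|-MT(t))_++2\varepsilon+2MT(t)\mathbf 1_{\varepsilon>1/2}.$$
Apply Proposition 3.1(b), and (7.3) with $s=t$. ∎

**Proposition 7.3.** *For large $t$, $u\le t/2$, and every unit vector $\nu$,*
$$cL(t)^2\le\mathbb E(\nu\cdot\gamma_u)^2\le CL(t)^2.$$
*Moreover, the density of $\gamma_u$ under $\mathbb P$ is at most $CL(t)^{-d}$.*

*Proof.* The upper bound follows from (7.3).

Let $H(\lambda)$ be the free energy in the environment $W(du',x+\lambda(t-u\vee u')\nu)$. This process is stationary in $\lambda$. By Girsanov's theorem, its derivative at $0$ is the $\Gamma$-mean of $\nu\cdot\gamma_u$. Hence, for $\lambda>0$,
$$\|H(\lambda)-H\|_2\le\lambda\,\big(\mathbb E(\nu\cdot\gamma_u)^2\big)^{1/2}. \tag{7.4}$$

Take $r=\delta t$ with $\delta<1/2$, and $\lambda=5ML(t)/r$. Let $\mathcal F$ be generated by the noise on $[t-r,t]$. Before time $t-r$, the approximations $\hat H$ and $\hat H(\lambda)$ of Lemma 7.2 use disjoint regions. They are therefore independent given $\mathcal F$, and
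$$\|H(\lambda)-H\|_2\ge\|H-\mathbf E[H|\mathcal F]\|_2-CT(t)e^{-cM}.$$

The variable $H^*=\log\int e^{h(t-r,y)}p_r(y)dy$ is independent of $\mathcal F$. So the standard deviation of $\mathbf E[H|\mathcal F]$ is at most $\|H-H^*\|_2$. Step 2 of Lemma 7.1, with $U(t-r,y;t,0)$ in place of $h(s,y)$, gives
$$\|H-H^*\|_2\le CT(r)\log(2/\delta)\le C\delta^{a/d}\log(2/\delta)\,T(t).$$
Fix $\delta$ small and $M$ large. By (7.1), the left side of (7.4) is at least $cT(t)$. Since $T(t)/\lambda\ge cL(t)$, the lower bound follows.

Finally, $\gamma_u$ is symmetric and log-concave. A log-concave density on $\mathbb R^d$ with covariance matrix $\Sigma$ is at most $C_d(\det\Sigma)^{-1/2}$ [LV]. This gives the density bound. ∎

Theorem 1.2 follows from (7.1), Proposition 3.1(a), and Proposition 7.3 with $u=0$.

## 8. Proof of Theorem 1.1

By Section 7, we may replace $\sigma$ and $\ell$ by $T$ and $L$. Put
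$$Y=h(s,z),\qquad\rho=t/s,\qquad M=K_1\Lambda,$$
where $K_1$ is a large constant. We fix $K_1$ first and $s_0$ afterwards. The constants $c,C$ below do not depend on $K_1$.

We have $L(s)/L(t)\ge c\rho^{-C}$ and $\rho\le e^{M/K_1}$. Thus an error of size $C(M\rho)^Ce^{-cM}$ is negligible compared with any fixed negative power of $M\rho$, once $K_1$ is large.

### 8.1 The upper bound

Let $\hat Y$ be the approximation of $Y$ given by Lemma 7.2. It depends on the noise in $\mathcal O=[0,s]\times\{|y-z|\le2ML(s)\}$. We have
$$|\operatorname{Cov}(H,Y-\hat Y)|\le CT(t)T(s)e^{-cM}.$$
Let $H^\flat$ be obtained from $H$ by resampling $\eta$ on $\mathcal O$. It is independent of $\hat Y$, and the pair $(H,H^\flat)$ is exchangeable. So
$$\operatorname{Cov}(H,\hat Y)=\mathbf E[(H-H^\flat)\hat Y]\le2MT(s)\,\mathbf E(H-H^\flat)_+.$$

Let $\varepsilon=\Gamma(\min_{u\le s}|\gamma_u-z|\le3ML(s))$. The other paths keep their energy after resampling, so $H-H^\flat\le-\log(1-\varepsilon)$. Treating $\varepsilon\le1/2$ and $\varepsilon>1/2$ separately,
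$$(H-H^\flat)_+\le2MT(s)\varepsilon+(H-H^\flat-MT(s))_+.$$
The pair $(H^\flat,H^s)$ has the law of $(H,H^s)$. By (7.2), the last term has mean at most $CT(s)\rho^Ce^{-cM}$. By (7.3) and Proposition 7.3,
$$\mathbf E\varepsilon\le\mathbb P(|\gamma_0-z|\le5ML(s))+C\rho^Ce^{-cM^2}\le C\big(ML(s)/L(t)\big)^d.$$
Combining these bounds,
$$\operatorname{Cov}(H,Y)\le CM^{d+2}\,T(s)^2\big(L(s)/L(t)\big)^d.$$

### 8.2 The lower bound

We now use $t\le s^{\log s}$. It ensures that $\log t$ and $M$ are smaller than any fixed positive power of $s$. Let $H'$ be obtained from $H$ by resampling all the noise on $[0,s]$, and set
$$\Xi=F(s,z;t,0)-8d\log t.$$

*Step 1: an inequality from association.* We claim that
$$2\operatorname{Cov}(H,Y)\ge\mathbf E(Y+\Xi-H')_+^2-\mathbf E(Y+\Xi-H)_+^2. \tag{8.1}$$
Since $Y$ is independent of the noise after time $s$, it suffices to prove this conditionally on that noise. Then $\Xi$ is a constant.

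Both $H$ and $Y$ are limits of nondecreasing functions of finitely many path energies. These energies have nonnegative covariances, because $Q\ge0$. By Pitt's theorem [Pi], nondecreasing functions of such a Gaussian vector are nonnegatively correlated.

Apply this to $\mathbf 1_{Y>\theta}$ and $\max(H,\theta+\Xi)=H+(\theta+\Xi-H)_+$. We get
$$\operatorname{Cov}(H,\mathbf 1_{Y>\theta})\ge\mathbf E\big[(\theta+\Xi-H')_+\mathbf 1_{Y>\theta}\big]-\mathbf E\big[(\theta+\Xi-H)_+\mathbf 1_{Y>\theta}\big].$$
Integration over $\theta\in\mathbb R$ gives (8.1).

Next restrict the integral $e^H=\int e^{h(s,y)+F(s,y;t,0)}dy$ to a cube of side $t^{-7}$ at $z$. This gives $Y+\Xi-H\le\omega_1+\omega_2-2$, where $\omega_1,\omega_2$ are as in Lemma 2.1 with $R=t$. So the last term of (8.1) is at most $Ce^{-t^2}$.

*Step 2: resampling changes the free energy.* Let $X=H+S-H'$, as in Lemma 4.1(ii). By exchangeability, $\mathbb P(X\ge0)\ge1/2$.

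Given the noise after time $s$, the variables $H-H^s$ and $H'-H^s$ are independent. Apply (2.1) to the first, and Jensen's inequality with (7.2) to the second. For $0\le q\le1$,
$$\mathbb Ee^{qX}\ge e^{\psi_s(q)}\,\mathbf Ee^{-q(H'-H^s)}\ge\exp\big(\psi_s(q)-Cq\Lambda T(s)\big).$$
Take $q=C_2\Lambda/T(s)$ with $C_2$ large. By Proposition 3.1(c), the right side exceeds $10$. Hence (4.2) gives
$$\mathbb P(X\ge v)>\tfrac14,\qquad v=\frac{T(s)}{2C_2\Lambda}. \tag{8.2}$$

*Step 3: prescribing the position.* Put
$$r=sM^{-3d/a},\qquad\varrho=3ML(2s),\qquad w=\frac{rT(r)}{\sqrt d\,\varrho},\qquad\Delta=[-w,w]^d.$$
We have $\sqrt s\le r<s$. By Proposition 3.1(a),
$$T(r)\le CM^{-3}T(s),\qquad cM^{-C}L(s)\le w\le L(s)/\sqrt d.$$

Consider the function
$$g(y)=\mathbb P(\gamma_s\in y+\Delta,\ X\ge v).$$
It is even, and it is log-concave by Lemma 4.1(ii). By Proposition 7.3, $g\le C|\Delta|L(t)^{-d}$. By (8.2) and (7.3), its integral over a centered ball of radius $CL(t)$ is at least $|\Delta|/8$.

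Thus the part of that ball where $g\ge c|\Delta|L(t)^{-d}$ is a symmetric convex set of volume at least $cL(t)^d$. Its width in every direction is at least $cL(t)$, so it contains a centered ball of comparable radius. Hence
$$g(z)\ge cM^{-C}\big(L(s)/L(t)\big)^d\qquad\text{for }|z|\le cL(t). \tag{8.3}$$

Define a set of paths and an event by
$$\mathcal H=\{\gamma_s\in z+\Delta,\ |\gamma_{s-r}-z|\le\varrho,\ |\gamma_{s+r}-z|\le\varrho\},$$
$$\mathcal S=\{\Gamma(\mathcal H)\ge e^{-M},\ H-H'\ge v/2\}.$$
Using (7.3) at scale $2s$, and $\mathbb P(S>v/2)=e^{-v/2}\le e^{-M}$, we find
$$\mathbf P(\mathcal S)\ge g(z)-C\rho^Ce^{-cM^2}-2e^{-M}. \tag{8.4}$$

*Step 4: moving the path to $z$.* Let $U_1^*$ be the supremum of $U(s-r,y;s,y')$ over $|y-z|\le\varrho$ and $y'\in z+\Delta$. For such $y,y'$, the choice of $w$ gives $p_r(y'-y)\le e^{T(r)}p_r(z-y)$.

Let $\bar U_1$ be the average of $U(s-r,y;s,z)$ under the probability measure proportional to $e^{h(s-r,y)}p_r(z-y)dy$. By Jensen's inequality, for $y'\in z+\Delta$,
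$$\int_{|y-z|\le\varrho}e^{h(s-r,y)+F(s-r,y;s,y')}dy\le e^{U_1^*+T(r)}\int e^{h(s-r,y)}p_r(z-y)dy\le e^{Y+T(r)+U_1^*-\bar U_1}.$$
Argue in the same way on $[s,s+r]$, with $F(s+r,y;t,0)$ in place of $h(s-r,y)$. This defines $U_2^*$ and $\bar U_2$. Multiplying the two bounds and integrating over $y'$ gives
$$H+\log\Gamma(\mathcal H)\le Y+F(s,z;t,0)+\log|\Delta|+2T(r)+\sum_{i=1}^2(U_i^*-\bar U_i). \tag{8.5}$$

The measure defining $\bar U_i$ is independent of the field being averaged. Also, $\varrho\le CM^CL(r)$. So Proposition 3.1(b) and (2.1) give
$$\mathbf P\big(U_i^*-\bar U_i>MT(r)\big)\le CM^Ce^{-cM}. \tag{8.6}$$

*Step 5: conclusion.* By (8.3)–(8.6), with probability at least $g(z)/2$ we have
$$Y+\Xi-H'\ge\frac v2-M-C\log t-4MT(r)\ge\frac v4.$$
The last inequality holds because $MT(r)\le CT(s)/M^2$, when $K_1$ and then $s_0$ are large. Inserting this in (8.1),
$$\operatorname{Cov}(H,Y)\ge\frac{v^2g(z)}{64}-Ce^{-t^2}\ge cM^{-C}\,T(s)^2\big(L(s)/L(t)\big)^d.$$
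Since $M=K_1\Lambda$ and $\Lambda\ge2$, the constants in both bounds can be absorbed into a power of $\Lambda$. This proves Theorem 1.1. ∎

Corollary 1.3 follows, since Theorem 1.2 gives $\ell(\rho s)/\ell(s)\ge c\sqrt\rho$, while $\log\Lambda=o(\log\rho)$.
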